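\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bJ}{\bar J}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\hA}{\widehat A}
\newcommand{\htau}{\widehat\tau}
\newcommand{\M}{\mathsf M}
\newcommand{\e}{\mathsf e}
\newcommand{\f}{\mathsf f}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\val}{\operatorname{val}}
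\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}
\title[The Motivic Beauville Decomposition]{The Motivic Beauville Decomposition for Lagrangian Compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Bae, Maulik, Shen and Yin on Lagrangian compactified Jacobian fibrations: the relative Chow motive has a Fourier-stable multiplicative decomposition, in which the Chern class $c_{2i}$ has weight exactly $2i$. The curves may have arbitrary planar singularities. The main new ingredient is that the Hilbert schemes of such singularities have mixed Tate motives in families.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
The ground field is $\C$. Chow groups and motives have rational coefficients.

\subsection{Overview}
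Let $p:\cC\to B$ be a flat projective family of integral locally planar curves of arithmetic genus $g\geq1$ over a nonsingular quasi-projective variety. Let $\pi:\bJ\to B$ be its compactified Jacobian of degree zero, and $J\subset\bJ$ the locus of line bundles. We always assume that $\bJ$ is nonsingular. We do not assume that $p$ has a section. We call $\pi$ \emph{Lagrangian} if it is a Lagrangian fibration for an algebraic symplectic form on $\bJ$. Algebraicity is automatic when $B$ is projective; see Example \ref{ex:alg} for the other case.

The motive of an abelian scheme has a canonical grading, due to Beauville \cite{Be} and Deninger--Murre \cite{DM}, which is compatible with the cup product and with the Fourier transform. Singular fibers can destroy it: by \cite{BMSY}, a family of curves with at most one node may have no multiplicative splitting of the perverse filtration, even in cohomology. Motivated by the Beauville--Voisin conjecture, Bae, Maulik, Shen and Yin predicted that the whole structure survives when $\pi$ is Lagrangian. We prove this.

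Let $\cP$ be Arinkin's Poincar\'e sheaf \cite{Ar}, and let $\mathfrak F=\td(T_{\bJ\times_B\bJ})^{-1/2}\cap\tau(\cP)$ be the Fourier transform. We use the relative Chow motives of \cite{CH}.

\begin{thm}\label{thm:main}
Assume that $\pi$ is Lagrangian. There is a decomposition
\[
\fh(\bJ)=\bigoplus_{i=0}^{2g}\fh_i(\bJ)\in\operatorname{CHM}(B),\qquad \fh_i(\bJ)=(\bJ,\fp_i,0),
\]
whose realization splits the perverse filtration on $R\pi_*\Q$, with the following properties.
\begin{enumerate}
\item $\fp_j\circ\mathfrak F\circ\fp_i=0$ if $i+j\neq2g$.
\item $\fp_k\circ[\Delta^{sm}_{\bJ/B}]\circ(\fp_i\times\fp_j)=0$ if $k\neq i+j$.
\item $c_{2i}(T_{\bJ})\in A^{2i}(\fh_{2i}(\bJ))$ for all $i$.
\end{enumerate}
\end{thm}

This is \cite[Conjectures 3.1 and 3.6]{BMSY}, in the form stated in \cite[Conjecture 0.2]{Gh}. It has the following consequence for Chow rings.

\begin{cor}\label{cor:main}
If $\pi$ is Lagrangian, then $A^\bullet(\bJ)=\bigoplus_{k,i}A^k(\fh_i(\bJ))$ is a bigraded ring. There is a relative theta class $\Theta\in A^1(\fh_2(\bJ))$, and $\Theta^{g-i+1}\cdot c=0$ for every monomial $c$ of codimension $2i\leq 2g$ in the Chern classes of $\bJ$.
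\end{cor}

We recall what was known. The paper \cite{BMSY} treats elliptic $K3$ surfaces, and the singular cohomology of Beauville--Mukai systems. For Hilbert schemes of $K3$ surfaces, Negu\c t--Oberdieck--Yin \cite{NOY} proved a multiplicative decomposition of the absolute motive. For general $\bJ$, the motivic results concern filtrations only. Maulik--Shen--Yin \cite{MSY1} constructed a multiplicative motivic perverse filtration, and Ghosh \cite{Gh} proved that $c_k(T_{\bJ})$ lies in its $k$-th step. The closest result is the recent theorem of Maulik--Shen--Yin \cite{MSY2} that $R\pi_*\Q$ has a multiplicative decomposition in $D^b_c(B)$ when $\pi$ is Lagrangian. They show that the Mukai vector of the convolution kernel is homogeneous in cohomology, by quantizing this kernel and applying the algebraic index theorem.

We take the idea of quantizing the kernel from \cite{MSY2}. The index theorem gives no information on rational equivalence, and our task is to bridge this gap. We show that the failure of homogeneity is pulled back from a universal variety, which parametrizes three finite subschemes of a curve on a symplectic surface. On that variety the cycle class map is injective, because of the following result.

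\begin{thm}\label{thm:tate}
Let $n_1,\dots,n_k\leq N$. Consider the variety of tuples $(f,Z_1,\dots,Z_k)$, where $f\in\C[x,y]/(x,y)^N$ and $Z_i\subset\A^2$ is a subscheme of length $n_i$, supported at the origin, on which $f$ vanishes. Its motive with compact support is mixed Tate.
\end{thm}

The proof applies the reduction method of Deligne--Lusztig \cite{DL}, in the affine form of He and He--Nie \cite{He1,He2,HN}, alternately with blow-ups of the singularity. A numerical counterpart is the polynomiality of point counts for affine Springer fibers of $\mathrm{GL}_n$, due to Kivinen--Tsai \cite{KT}.

Homogeneity of the kernel is the source of multiplicativity. For (1) and (3) we also need the full Fourier vanishing \eqref{eq:FV}, which \cite{MSY2} leaves open even in cohomology. We deduce it from homogeneity and a factorization of $\cP$ through the theta divisor.

\subsection{Outline of the Paper}
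Section \ref{sec:kernel} identifies the convolution kernel and relates it to Hilbert schemes of surfaces. Section \ref{sec:quant} computes its Todd class in homology for families of symplectic surfaces. Section \ref{sec:tate} proves Theorem \ref{thm:tate}, and Section \ref{sec:chow} uses it to lift the computation to Chow groups. Section \ref{sec:dec} contains the proof of Theorem \ref{thm:main} and two examples.

\section{Arinkin's Sheaf and the Convolution Kernel}\label{sec:kernel}
In this section $\pi$ need not be Lagrangian. We write $d=\dim B$, and $\bJ^k$ for the $k$-fold product over $B$.

\subsection{Preliminaries}
The fibers of $\pi$ are integral local complete intersections \cite{AIK}. Since $\bJ$ is nonsingular, so are the relative Hilbert schemes $\cC^{[n]}$: for large $n$ they are smooth over $\bJ$ locally on $B$, and one lowers $n$ by removing general points. We have the Severi inequality, which says that curves of geometric genus $g-\delta$ occur in codimension at least $\delta$. Moreover $R\pi_*\Q$ has full support. See \cite[Lemma 2.1 and Proposition 1.2]{Gh} for both facts. In particular $\bJ\setminus J$ has codimension at least $2$.

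Let $\iota:\bJ\to\bJ$ be the map $F\mapsto F^\vee$. By \cite{Ar}, the sheaf $\cP$ on $\bJ^2$ is maximal Cohen--Macaulay and flat over both factors. It is the direct image of the Poincar\'e bundle on $U=(J\times_B\bJ)\cup(\bJ\times_BJ)$, and $\cP^\vee=(\iota\times1)^*\cP$. It defines an equivalence $\Phi$, whose inverse has kernel $\cP^\vee\otimes\omega_\pi[g]$. The bundle $\omega_\pi$ is pulled back from $B$. These statements are \'etale local on $B$, and $\cP$ is rigidified along the zero section, so no section of $p$ is needed.

Put $\ft=\td(T_{\bJ})^{1/2}$. The Mukai vector of a coherent sheaf $\mathcal E$ on $\bJ^k$ is
\[
v(\mathcal E)=p_1^*\ft^{-1}\cdots p_k^*\ft^{-1}\cap\tau(\mathcal E)\in A_\bullet(\bJ^k).
\]
By Riemann--Roch \cite[Chapter 18]{Fu}, $v$ takes compositions of kernels to compositions of relative correspondences.

Let $\hA=e^{-c_1/2}\td$, which is invariant under duality. For a Gorenstein variety $G$, put $\htau(G)=e^{c_1(\omega_G)/2}\cap\tau(\cO_G)$. For a local complete intersection morphism $f:G'\to G$ we have
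\begin{equation}\label{eq:verdier}
\htau(G')=\hA(T_f)\cap f^*\htau(G).
\end{equation}
We omit push-forwards along finite maps from the notation.

\subsection{The Graph of Addition}
Let $\Xi\subset\bJ^3$ be the set of triples such that $F_1\otimes F_2\cong F_3$ on the smooth locus of the curve. The next lemma refines Arinkin's dimension estimate.

\begin{lem}\label{lem:dim}
Let $Y\subset\Xi$ be a subvariety. Suppose that, for $k$ of the three indices $i$, the projection $p_i(Y)$ does not meet $J$. Then $\dim Y\leq d+2g-k$.
\end{lem}
\begin{proof}
Fix a curve $C_b$ of geometric genus $g-\delta$, and fix $F_1,F_2$. Let $D$ be either $\bJ_b$ or $\bJ_b\setminus J_b$, and let $K\subset D$ be a subvariety of admissible sheaves $F_3$. The preimage of $K$ under the action $J_b\times D\to D$ has dimension $\dim K+g$. The elements of $J_b$ which are trivial on the smooth locus form countably many cosets of a subgroup of dimension $\delta$. Projecting to $D$ therefore gives $\dim K\leq\dim D-g+\delta$. Now let $F_1,F_2$ and $b$ vary, and use the Severi inequality.
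\end{proof}

Let $\Gamma\subset\bJ^3$ be the closure of the graph of the group law of $J$, and $\nu:G\to\Gamma$ its normalization. The kernel of the convolution $\Phi^{-1}(\Phi(-)\otimes\Phi(-))$ is
\[
\cK=Rp_{123*}(\cP_{14}\otimes\cP_{24}\otimes\cP^\vee_{34})\otimes\omega_\pi[g].
\]

\begin{prop}\label{prop:G}
We have $\cK\cong\nu_*\cO_G$. The variety $G$ is Gorenstein, with $\omega_G\cong p_{12}^*\omega_{\bJ^2}$. The singular locus of $\Gamma$ has codimension at least $3$.
\end{prop}
\begin{proof}
The support of $\cK$ lies in $\Xi$; see \cite[Section 7]{Ar}, \cite[Section 3]{MSY1}, or the proof of \cite[Proposition 2.6]{Gh}. So it has dimension at most $e=d+2g$. By flatness over the fourth factor, $\cP_{14}\otimes\cP_{24}\otimes\cP_{34}^\vee$ is maximal Cohen--Macaulay on $\bJ^4$. Hence $\cK\in D^{\leq0}$, and its Grothendieck dual lies in $D^{\leq-e}$. The dual of a sheaf of dimension at most $e$ lies in $D^{\geq-e}$. By biduality, $\cK$ is a Cohen--Macaulay sheaf of dimension $e$.

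Let $U_i=p_i^{-1}(J)\subset\bJ^3$. Each $\Gamma\cap U_i$ is the graph of a morphism on $J\times_B\bJ$, and so is nonsingular. For $i=3$ the morphism is $F_1=F_3\otimes F_2^\vee$. Lemma \ref{lem:dim} with $k=3$ gives the last assertion.

By the theorem of the square \cite[Lemma 6.5]{Ar}, $\cK$ is isomorphic to $\cO_\Gamma$ on each of $U_1$ and $U_2$. By Lemma \ref{lem:dim} with $k=2$, and since $\bJ\setminus J$ has codimension at least $2$, the complement of $U_1$ in $\operatorname{Supp}\cK$ has codimension at least $2$. Thus $\cK$ is the direct image of $\cO_{\Gamma\cap U_1}$, which is $\nu_*\cO_G$. So $G$ is Cohen--Macaulay. The formula for $\omega_G$ holds on $U_1$, and hence everywhere.
\end{proof}

\subsection{The Theta Divisor}
Let $\theta\in A^1(\bJ)$ be the class which is trivial along the zero section and restricts to the symmetric theta class on the generic fiber. It is unique because the fibers are integral. Let $\rho=p_{23}:G\to\bJ^2$.

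\begin{prop}\label{prop:theta}
There is a line bundle $\mathcal L$ on $G$ with $c_1(\mathcal L)=p_1^*\theta-p_2^*\theta-p_3^*\theta$, such that $R\rho_*\mathcal L$ is isomorphic to $\cP$ or to $\cP^\vee$.
\end{prop}
\begin{proof}
Assume first that $p$ has a section $\infty$ in its smooth locus, and put $\vartheta=\det R\Gamma(F((g-1)\infty))^{-1}\in\operatorname{Pic}(\bJ)$.

\step1 We show that $\Phi(\vartheta)$ is a line bundle. Embed a fiber $C$ in a nonsingular surface $S$, and let $n\gg0$. Consider the isospectral Hilbert scheme $S^{[n]}\xleftarrow{a}\widetilde S\xrightarrow{b}S^n$ and the projective bundle $\alpha:C^{[n]}\to\bJ_C$ given by $Z\mapsto I_Z(n\infty)$. Arinkin's construction \cite[Section 4]{Ar} reads
\[
\alpha^*\cP_{F}\otimes\det\cO^{[n]}\cong\big(a_*b^*(F^\vee)^{\boxtimes n}\big)^{\mathrm{sign}}.
\]
For $L=\cO((n+g-1)\infty)$ we have $\alpha^*\vartheta\cong\det L^{[n]}$. Hence $\alpha^*(\cP_F\otimes\vartheta)$ is given by the same formula with $F^\vee\otimes L$ in place of $F^\vee$.

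The variety $\widetilde S$ is Cohen--Macaulay and $b^{-1}(C^n)$ has codimension $n$, so the pull-back is also the derived pull-back. Moreover $Rb_*\cO=\cO$ by Haiman's theorems \cite{Ha}. Therefore
\[
R\Gamma(\bJ_C,\cP_F\otimes\vartheta)=\wedge^nH^0(C,F^\vee\otimes L).
\]
This is a line in degree $0$, for every $F\in\bJ_C$.

\step2 The kernel of $\Phi^{-1}(\Phi(\vartheta)\otimes\Phi(-))$ lies in $D^{\leq0}$, by Step 1 and because $\pi$ has relative dimension $g$. By Proposition \ref{prop:G} this kernel is $R\rho_*p_1^*\vartheta$. Thus $R^i\rho_*p_1^*\vartheta=0$ for $i>0$.

\step3 The map $\rho$ is an isomorphism over $U$. The complement of $\rho^{-1}(U)$ has codimension at least $2$, by Lemma \ref{lem:dim}. On the generic fiber of $U$, the bundle $p_1^*\vartheta\otimes p_2^*\iota^*\vartheta^{-1}\otimes p_3^*\vartheta^{-1}$ is the Poincar\'e bundle or its inverse, according to the sign convention. As $U\to B$ has integral fibers, the same holds on $U$ after a twist from $B$. Let $\mathcal L$ be this twist. Then $R\rho_*\mathcal L=\rho_*\mathcal L$ is the direct image of $\mathcal L|_U$, which is $\cP$ or $\cP^\vee$.

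In general, define $\mathcal L$ as the reflexive extension of $\cP^{\pm1}|_U$. Its invertibility and the formula for $R\rho_*\mathcal L$ are \'etale local on $B$. The formula for $c_1(\mathcal L)$ can be checked on the generic fiber and along the zero section.
\end{proof}

\subsection{Addition on Hilbert Schemes}
Let $S\to V$ be a family of curves or surfaces. We denote by
\[
\Gamma_n(S)\subset S^{[n]}\times_VS^{[n]}\times_VS^{[2n]}
\]
the closure of the set of triples $(Z_1,Z_2,Z_1\sqcup Z_2)$, and by $G_n(S)$ its normalization. On $\Gamma_n(S)$ we have $Z_1,Z_2\subset Z_3$. Let $W_n(S)\supset\Gamma_n(S)$ be the reduced locus of all triples whose cycles satisfy $[Z_1]+[Z_2]=[Z_3]$.

Let $L$ be a line bundle on $\cC$ of degree $n\geq2g-1$. We attach to a triple the sheaves $F_1=I_{Z_1}\otimes L$, $F_2=I_{Z_2}\otimes L$ and $F_3=I_{Z_3}\otimes L^2$. This gives morphisms
\begin{equation}\label{eq:q}
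W_n(\cC)\longrightarrow\cC^{[n]}\times_B\cC^{[n]}\times_B\bJ\xrightarrow{\ q\ }\bJ^3,
\end{equation}
where $q$ is smooth and projective.

\begin{lem}\label{lem:W}
The first map in \eqref{eq:q} is finite, and $G_n(\cC)$ is the pull-back of $G$ along $q$. The locus in $W_n(\cC)$ where neither $Z_1$ nor $Z_2$ is a Cartier divisor has dimension at most $d+2n-2$.
\end{lem}
\begin{proof}
The first map is proper. Two isomorphic ideals with the same cycle differ by a rational function which is invertible on the smooth locus of the curve. Up to scalars there are countably many such functions, so the fibers are finite. Thus $\Gamma_n(\cC)\to q^{-1}(\Gamma)$ is finite and birational. The last assertion follows from Lemma \ref{lem:dim}, since $W_n(\cC)$ maps to $\Xi$.
\end{proof}

\begin{prop}\label{prop:surface}
Let $S\to V$ be a smooth quasi-projective family of surfaces over a nonsingular variety. The singular locus of $\Gamma_n(S)$ has codimension at least $3$. The variety $G_n(S)$ is Gorenstein, and its canonical bundle is pulled back from $S^{[n]}\times_VS^{[n]}\times_VS^{[2n]}$.
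\end{prop}
\begin{proof}
We prove that $G_n(S)$ is Cohen--Macaulay, that the singular locus is as claimed, and that the ramification divisor of $G_n(S)\to S^{[n]}\times_VS^{[n]}$ is the divisor of $\det(\cO_{Z_3}\to\cO_{Z_1}\oplus\cO_{Z_2})$. These assertions are analytically local, so we may assume $S=\mathbb P^2$.

Let $\cC\to B$ be the family of all integral plane curves of a large degree. Its compactified Jacobian is nonsingular, being open in a moduli space of stable sheaves on $\mathbb P^2$. The map $\cC^{[2n]}\to S^{[2n]}$ is smooth and surjective, and $\Gamma_n(\cC)$ is the pull-back of $\Gamma_n(S)$. By adding general points of the curve, we see that a product of $\Gamma_n(\cC)$ with an affine space is locally isomorphic to $\Gamma_{n'}(\cC)$, for any $n'\geq n$. The first two assertions now follow from Lemma \ref{lem:W} and Proposition \ref{prop:G}.

Consider a prime divisor of $G_{n'}(\cC)$ along which $Z_1$ meets $Z_2$. At its general point one of them is Cartier, by Lemma \ref{lem:W}. So it is the strict transform of a divisor in $\cC^{[n']}\times_B\cC^{[n']}$. That divisor contains no fiber over $B$, and therefore dominates $B$. Its general point is thus a pair of reduced divisors on a nonsingular curve with one common point. This reduces the third assertion to $n=1$, where $G_1(S)$ is the blow-up of the diagonal in $S^2$.
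\end{proof}

\section{Quantization and Purity in Homology}\label{sec:quant}
Let $(M,\sigma)$ be a nonsingular symplectic variety of dimension $2m$. We use two results on its formal quantizations $\cO_\hbar$.

\begin{enumerate}
\item[(Q1)] If $M$ is affine, it has a quantization with constant period $[\sigma]$ \cite{BK}. For this quantization, every square root of the canonical bundle of a nonsingular locally closed Lagrangian subvariety deforms to a complete $\C[[\hbar]]$-flat $\cO_\hbar$-module. This is a case of \cite[Theorem 1.1.4]{BGKP}; see also \cite{DS}. The Atiyah class of $\cO_\hbar$ occurring in that theorem vanishes, because $\cO_\hbar$ has an anti-automorphism with $\hbar\mapsto-\hbar$ \cite[Section 2.3]{Lo}.
\item[(Q2)] Let $\mathcal E_\hbar$ be a perfect complex over a quantization of $M^{an}$, supported on a closed subvariety $\Gamma$, and let $\mathcal E$ be its reduction modulo $\hbar$. Let $\eta\in H^2(M,\C((\hbar)))$ be the characteristic class of the quantization. Then
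\[
\operatorname{ch}_\Gamma(\mathcal E)\,\hA(T_M)^{1/2}e^{\eta}\in H^\bullet_\Gamma(M,\C((\hbar)))
\]
vanishes in degrees greater than $2m$. Indeed, the index theorem of \cite{BNT} identifies this class with the trace density of the Chern character of $\mathcal E_\hbar[\hbar^{-1}]$. That Chern character lifts to negative cyclic homology, on which the trace density takes values in degrees $2m,2m-2,\dots$. This use of the index theorem is due to Baranovsky and Ginzburg; see \cite{Ba,MSY2}.
\end{enumerate}

\begin{prop}\label{prop:lag}
Let $M$ be quasi-projective, and let $\Gamma\subset M$ be a closed Lagrangian subvariety whose singular locus has codimension at least $3$. Suppose that its normalization $G$ is Gorenstein, and that $\omega_G$ is the pull-back of a line bundle $L$ on $M$. Then
\[
\htau(G)=\hA(T_M)^{1/2}\cap[\Gamma]\quad\text{in }H^{BM}_\bullet(\Gamma,\Q).
\]
\end{prop}
\begin{proof}
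We first reduce to the case where $M$ is affine and $\omega_G$ is a square.

\step1 Let $k$ be large and odd, and let $M_1\to M\times\mathbb P^k$ be the $\mathbb G_m$-torsor of isomorphisms $L\cong\cO(2)$. Let $M_2$ be the fiber square over $M_1$ of a Jouanolou device, that is, of an affine bundle over $M_1$ with affine total space. Then $M_2$ is affine, and $r:M_2\to M$ is smooth. Both $r^*L$ and $\omega_r$ are squares. The Gysin sequence shows that $r^*$ is injective on $H^{BM}_\bullet(\Gamma,\Q)$.

A splitting of $T_{M_2}\to r^*T_M$ embeds the total space of $T_r^\vee$ in the cotangent bundle of $M_2$. On this total space, the sum of $r^*\sigma$ and the canonical $2$-form is nondegenerate on an affine neighborhood $M_3$ of the zero section. The subvariety $r^{-1}(\Gamma)\subset M_3$ is Lagrangian, and $T_{M_3}|_{M_2}=r^*T_M\oplus T_r\oplus T_r^\vee$. By \eqref{eq:verdier}, the assertion for $r^{-1}(\Gamma)$ implies the assertion for $\Gamma$.

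\step2 Now let $\mathcal E$ be the direct image on $M$ of a square root of $\omega_G$. Let $j$ be the inclusion of the complement of the singular locus of $\Gamma$. By (Q1), $j^*\mathcal E$ has a quantization $\mathcal E^\circ_\hbar$. Since $\mathcal E$ is Cohen--Macaulay and the singular locus has codimension at least $3$, we have $j_*j^*\mathcal E=\mathcal E$ and $R^1j_*j^*\mathcal E=0$. Hence $\varprojlim j_*(\mathcal E_\hbar^\circ/\hbar^l)$ is a quantization of $\mathcal E$. It has a finite projective resolution, which we analytify.

Put $\gamma=\hA(T_M)^{-1/2}\cap\htau(G)$. By (Q2), $e^\eta\cap\gamma=[\Gamma]$. As $G$ is normal, $\gamma$ has no term of codimension one. Thus $\eta\cap[\Gamma]=0$, and $\gamma=e^{-\eta}\cap[\Gamma]=[\Gamma]$.
\end{proof}

\begin{cor}\label{cor:hom}
In Proposition \ref{prop:surface}, suppose that $V$ is a vector space, and that $S$ has a closed $2$-form $\varpi$ which is symplectic on the fibers. Let $T_1,T_2,T_3$ be the tangent bundles, relative to $V$, of the three Hilbert schemes. Then
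\[
\htau(G_n(S))=\hA(T_1+T_2+T_3)^{1/2}\cap[\Gamma_n(S)]\quad\text{in }H^{BM}_\bullet(\Gamma_n(S),\Q).
\]
\end{cor}
\begin{proof}
Summing $\varpi$ over the points of $Z_i$ gives a closed $2$-form $\varpi_i$ on the $i$-th Hilbert scheme, symplectic on the fibers. Give
\[
M=(S^{[n]}\times_VS^{[n]}\times_VS^{[2n]})\times V^\vee
\]
the sum of $\varpi_1+\varpi_2-\varpi_3$ and the canonical form of $V\times V^\vee$. This form is symplectic, and $\Gamma_n(S)\times\{0\}$ is Lagrangian. Apply Propositions \ref{prop:surface} and \ref{prop:lag}.
\end{proof}

\section{Tate Motives of Planar Singularities}\label{sec:tate}
\subsection{Mixed Tate Motives}
For a separated morphism of finite type $f:Y\to\Sigma$, put $\M(Y)=f_!\Q$ in the category of Beilinson motives over $\Sigma$ \cite{CD}. By \'etale descent we may allow $Y$ to be an algebraic space. Let $\langle Y\rangle$ be the thick subcategory generated by the Tate twists of $\M(Y)$. We call $Y$ \emph{Tate over} $\Sigma$ if $\M(Y)\in\langle\Sigma\rangle$, and simply \emph{Tate} if $\Sigma$ is a point. The following standard facts will be used throughout.
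\begin{itemize}
\item A closed subspace and its complement give an exact triangle. Proper bijective morphisms preserve $\M$. Being Tate over a base is stable under base change, fiber products and composition.
\item We have $\langle Y'\rangle=\langle Y\rangle$ if $Y'\to Y$ is an affine bundle, a projective bundle, or a torsor under an iterated extension of groups $\mathbb G_a$ and $\mathrm{GL}_r$. For $\mathbb G_m$ this holds because the first Chern class is nilpotent, and the case of $\mathrm{GL}_r$ follows by passing to the flag bundle.
\item We have $\M(Y)\in\langle Y'\rangle$ if $Y'\to Y$ is a finite \'etale cover, or is smooth with a section.
\end{itemize}

The next lemma is the argument of Totaro \cite{To} for linear varieties.

\begin{lem}\label{lem:inj}
If a variety $Y$ is Tate, then $A_i(Y)\to H_{2i}^{BM}(Y,\Q)$ is injective.
\end{lem}
\begin{proof}
The weight complex of $Y$ \cite{GS} is the image of its motive with compact support under an exact functor \cite{Bo}. So it lies in the thick subcategory generated by the Lefschetz motives. The cycle class map $A_i\to H_{2i}$, applied to this complex, is therefore a quasi-isomorphism. In degree zero it gives $A_i(Y)\cong W_{-2i}H_{2i}^{BM}(Y,\Q)$.
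\end{proof}

\subsection{The Reduction Method}
Let $\gamma$ be an element of $\mathrm{GL}_m$ or of its loop group, acting on the flag variety or on the affine flag variety. For elements $w_i$ of the corresponding (extended) Weyl group, let $Y(w_1,\dots,w_k)$ be the space of sequences of flags $F_0,\dots,F_k=\gamma F_0$ with $(F_{i-1},F_i)$ in relative position $w_i$. We use three elementary moves \cite[proof of Theorem 1.6]{DL}, \cite{He2}.
\begin{enumerate}
\item Two consecutive entries may be multiplied if their lengths add.
\item The entries may be permuted cyclically.
\item For a simple reflection $s$, the space $Y(s,s,w_3,\dots)$ is the disjoint union of an $\A^1$-bundle over $Y(w_3,\dots)$ and a $\mathbb G_m$-bundle over $Y(s,w_3,\dots)$.
\end{enumerate}
These moves work in families and commute with the centralizer of $\gamma$. Call a set $\Omega$ of elements \emph{terminal} if every element can be brought into $\Omega$ by conjugations by simple reflections which do not increase the length. By induction on length, all the motives $\M(Y(w_1,\dots,w_k))$ lie in the thick subcategory generated by the twists of the $\M(Y(w))$ with $w\in\Omega$.

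\begin{lem}\label{lem:finite}
Let $\gamma$ be an endomorphism of a vector bundle on a space $Y$, and let $Y^\gamma$ be the space of $\gamma$-stable complete flags in it. Then $\langle Y^\gamma\rangle$ contains the motive of every space of $\gamma$-stable partial flags. If $\gamma$ is invertible, it contains the motive of every $Y(w_1,\dots,w_k)$.
\end{lem}
\begin{proof}
Consider the space of all endomorphisms together with a stable complete flag, and its analog for partial flags. Both are smooth over $Y$, and the map between them is proper and generically finite on each fiber. Pull-back followed by push-forward is multiplication by the degree. Base change along $\gamma$ gives the first assertion.

The standard Coxeter elements of Young subgroups form a terminal set in the symmetric group \cite{GP}. For such an element, $Y(w)$ parametrizes a stable partial flag together with a cyclic line in each graded piece. Allowing an arbitrary line in one of the pieces gives a projective bundle. The non-cyclic lines are stratified by the dimension of the stable subspace they generate. Each stratum parametrizes a finer stable flag with a cyclic line in a smaller piece. By induction on the total rank of the pieces carrying a line, we are reduced to the first assertion.
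\end{proof}

\subsection{Affine Springer Fibers}
Fix distinct points $a_1,\dots,a_r$ on the affine line with coordinate $t$, and put $t_i=t-a_i$. For $I\subset\{1,\dots,r\}$ let $K_I=\prod_{i\in I}\C((t_i))$ and $\widetilde R_I=\prod_{i\in I}\C[[t_i]]$. We drop the index when $I$ is the whole set. The subgroup $\Pi\subset K^\times$ generated by the rational functions $t-a_i$ acts simply transitively on the $\widetilde R$-lattices in $K$.

Let $\Sigma$ be a connected nonsingular affine variety. A \emph{germ} over $\Sigma$ with set of branches $I$ is a pair $x,y\in\prod_{i\in I}t_i\cO(\Sigma)[[t_i]]$ such that the orders of $x$ on the branches, and the number $\delta=\dim\widetilde R_I/\C[[x,y]]$, are finite and constant on $\Sigma$. Then $K_I$ has a constant dimension $m$ over $\C((x))$. Let $y_1,\dots,y_m$ be the eigenvalues of $y$, which are Puiseux series in $x$. We have
\[
\sum_{j\neq k}\val(y_j-y_k)=2\delta+m-|I|.
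\]
Each term on the left is upper semicontinuous. So the constancy of $\delta$ is equivalent to the constancy of all the $\val(y_j-y_k)$.

Let $\Fl(x,y)\to\Sigma$ be the space of complete chains of lattices $\Lambda_j\supset\Lambda_{j+1}$ in $K_I$ with $\Lambda_{j+m}=x\Lambda_j$ and $y\Lambda_j\subset\Lambda_j$.

\begin{prop}\label{prop:springer}
Let $(x_\alpha,y_\alpha)$ be germs over $\Sigma$ whose sets of branches partition $\{1,\dots,r\}$. Then $\big(\prod_\alpha\Fl(x_\alpha,y_\alpha)\big)/\Pi$ is Tate over $\Sigma$.
\end{prop}
\begin{proof}
We use induction on $\sum\delta_\alpha$. If this is zero, each factor is the discrete set $\mathbb Z$ and the quotient is $\Sigma$. Otherwise choose a germ $(x,y)$ with $\delta>0$. We modify its factor by operations which commute with $\Pi$, and omit the other factors and the quotient from the notation.

Every lattice $\Lambda$ below is stable under $x$ and $x^ky$, for a bounded $k$. It therefore has bounded colength in $\widetilde R\Lambda$. As in \cite{KL}, all the quotients by $\Pi$ are then separated algebraic spaces of finite type.

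\step1 We may assume that the $\val y_j$ are finite and constant. Indeed, replacing $y$ by $y-\phi(x)$ does not change $\Fl(x,y)$. Let $e_j\leq\infty$ be the first non-integral exponent of $y_j$. It is constant, because it is the least valuation of a difference between $y_j$ and a conjugate. Assume that $e_1$ is the largest. If $e_1<\infty$, let $\phi$ be the part of $y_1$ with integral exponents. Then $\val(y_j-\phi)\leq e_j\leq e_1$, and so
\[
\val(y_j-\phi)=\min\{\val(y_j-y_1),e_1\}.
\]
If $e_1=\infty$, take $\phi=y_1+x^k$ with $k$ large.

Write $K_I=\prod_\mu K_\mu$, where $y$ has valuation $\mu>0$ on $K_\mu$. For $\mu=a/b$ in lowest terms, put $v=y^b/x^a$, and let $u$ be a Laurent monomial in $x,y$ of valuation $1/b$. The monomials $u,v$ generate the same group as $x,y$.

\step2 The space $\Fl(x,y)$ is a finite union of spaces $Y(w)$ for $\gamma=y$. We view the extended affine Weyl group as the group of $m$-periodic permutations of $\mathbb Z$. By He--Nie \cite{HN}, in the form of \cite[Theorem 2.3]{He1}, the following elements $w=w'\xi$ form a terminal set:
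\begin{itemize}
\item $w'$ lies in a finite standard parabolic subgroup $W'$;
\item $\xi$ is of minimal length in $W'\xi W'$ and permutes the simple reflections of $W'$;
\item $\xi$ is straight, that is, $\ell(\xi^k)=k\ell(\xi)$ for all $k\geq1$.
\end{itemize}
It suffices to treat such a $w$, with $Y(w)$ nonempty. Forget the lattices indexed by the simple reflections of $W'$. We obtain a partial chain $\Lambda_\bullet$ such that $(\Lambda_\bullet,y\Lambda_\bullet)$ is in position $\xi$. Its graded pieces are indexed by intervals of $\mathbb Z$, which we call blocks, and $\xi$ permutes the blocks.

\step3 We describe these partial chains. By the properties of $\xi$, the pair $(\Lambda_\bullet,y^k\Lambda_\bullet)$ is in position $\xi^k$ for all $k\geq1$. Choose $k$ such that $\xi^k$ is a translation $j\mapsto j+km\mu_j$. For each member $\Lambda$ of the chain and each $l\geq1$, the elementary divisors of $y^{kl}$ on $\Lambda$ have valuations $kl\mu_j$. Hence the $\mu_j$ are the valuations of the eigenvalues of $y$.

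If $\mu$ is the least of them, then $x^{-k\mu}y^k$ preserves $\Lambda$, and its Fitting decomposition splits off $\Lambda\cap K_\mu$. By induction $\Lambda=\bigoplus_\mu(\Lambda\cap K_\mu)$, and $x^{-k\mu}y^k$ is an automorphism of each summand. The position $\xi^k$ now forces the graded piece at the block of $j$ to come from $K_{\mu_j}$.

Straightness implies that every inversion of $\xi$ is an inversion of $\xi^k$. So $\xi$ is increasing on each set $\{j:\mu_j=\mu\}$. The condition on $(\Lambda_\bullet,y\Lambda_\bullet)$ therefore says exactly that $y$ shifts each chain $\Lambda_\bullet\cap K_\mu$ by a prescribed number of steps. Equivalently, $v$ fixes the members of this chain and $u$ shifts them. Thus our partial chains are the collections, indexed by $\mu$, of $u$-periodic $v$-stable partial chains in $K_\mu$ of prescribed types.

\step4 To recover a point of $Y(w)$, we choose complete flags in the graded pieces. Modulo $x$, the pieces of slope $a/b$ are permuted by $y$ in cycles of length $b$, and going around a cycle is multiplication by $v$. So for each cycle we choose flags $F_0,\dots,F_b=vF_0$ in one piece, with successive positions prescribed by $w'$. By Lemma \ref{lem:finite}, it suffices to treat the product over $\mu$ of the spaces of complete $u$-periodic $v$-stable chains in $K_\mu$.

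\step5 Blow up torus-fixed points, starting with the origin of the $(x,y)$-plane, until all the slopes $\mu$ occur as exceptional divisors. Along the divisor of slope $\mu$, the strict transform of the germ has the ring $\C[[u]][v^{\pm1}]\subset K_\mu$. Each blow-up at a point of multiplicity $e$ lowers $\delta$ by $\binom e2$, and these multiplicities depend only on the orders of $x$ and $y$. So the total $\delta$-invariant of the strict transform is constant on $\Sigma$, and is less than $\delta$.

By semicontinuity, the differences of the eigenvalues of $v$ over $\C((u))$ have constant valuations. In particular, the partition of the branches of slope $\mu$ by the constant term $c$ of $v$ is the same at all points of $\Sigma$, and each part is a germ $(u,v-c)$. Every $v$-stable lattice splits along this partition. The space in Step 4 is thus a finite disjoint union, indexed by shuffles, of copies of $\prod_{\mu,c}\Fl(u,v-c)$. The induction hypothesis applies.
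\end{proof}

\subsection{Hilbert Schemes}
The following is a motivic form of a relation of Rennemo \cite{Re}.

\begin{lem}\label{lem:split}
Let $\mathcal R\to\Sigma$ be a flat projective family of integral locally planar curves, with a section $\infty$ in the smooth locus. Then $\M(\mathcal R^{[n]})$ is a direct summand of $\M(\mathcal R^{[n+1]})$.
\end{lem}
\begin{proof}
Embed the family in a projective space by a large multiple of $\infty$. It is then pulled back from an open subset of a Hilbert scheme of pointed curves, which is nonsingular and versal for the singularities. Over that base the compactified Jacobian is nonsingular \cite{FGS}. By base change, we may assume that all the $\mathcal R^{[n]}$ and the general fiber are nonsingular. We can then use relative Chow correspondences.

Let $i_n:\M(\mathcal R^{[n+1]})\to\M(\mathcal R^{[n]})$ be the pull-back along $Z\mapsto Z+\infty$. Let $t_n$ be the map in the other direction given by the incidence correspondence. We claim that
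\[
i_nt_n=1+t_{n-1}i_{n-1}.
\]
All the terms are cycles of dimension $\dim\Sigma+n$ on $\{(Z,Z'):Z\subset Z'+\infty\}$. This set is the union of the diagonal and a copy of the nested Hilbert scheme $\mathcal R^{[n-1,n]}$. Its fibers over $\Sigma$ have dimension at most $n$, because the punctual nested Hilbert scheme of a surface in lengths $(k-1,k)$ has dimension $k-1$ \cite{ES}. So the claim can be checked on the generic fiber, where it is the classical identity for symmetric powers.

By induction, $i_nt_n$ is annihilated by a polynomial whose roots are positive integers. Hence it is invertible.
\end{proof}

\begin{cor}\label{cor:punctual}
The punctual Hilbert schemes of a germ over $\Sigma$ are Tate over $\Sigma$.
\end{cor}
\begin{proof}
We may assume $I=\{1,\dots,r\}$. Pinch $\mathbb P^1\times\Sigma$ along the points $a_i$ to a family $\mathcal R$ of rational curves whose only possible singularity has the completed ring $\C[[x,y]]$. It is flat because $\delta$ is constant. Let $\operatorname{Gr}$ be the space of $\C[[x,y]]$-lattices in $K$. By Lemma \ref{lem:finite} and Proposition \ref{prop:springer}, $\operatorname{Gr}/\Pi$ is Tate over $\Sigma$.

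Glue a lattice to the trivial bundle on $\mathbb P^1\setminus\{a_i\}$, and twist by a multiple of $\infty$ to get degree zero. This defines a proper map from $\operatorname{Gr}/\Pi$ to the compactified Jacobian of $\mathcal R$. It is bijective, because the units on $\A^1\setminus\{a_i\}$ are $\C^\times\times\Pi$. Hence $\mathcal R^{[n]}$ is Tate over $\Sigma$ for large $n$, and so for all $n$ by Lemma \ref{lem:split}. Finally, $\mathcal R^{[n]}$ is stratified by products of punctual Hilbert schemes with symmetric powers of $\mathbb P^1\setminus\{a_i\}$. We conclude by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tate}]
Let $l\gg N$. Let $\mathcal U$ be the variety of monic polynomials in $y$ of degree $N$ over $\C[x]/x^l$ whose discriminant has order at most $N(N-1)$. The map $\mathcal U\to\C[x,y]/(x,y)^N$ is smooth. It has the section $f\mapsto f+x^N+y^N$, where $f$ is represented in degrees less than $N$. So it suffices to prove that the pull-back of our variety to $\mathcal U$ is Tate.

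The variety $\mathcal U$ is a finite union of root valuation strata. Goresky--Kottwitz--MacPherson \cite[Sections 4 and 8]{GKM} show that each stratum receives a map from a variety $\Sigma$, which parametrizes the truncated Puiseux expansions of the labeled roots. This map is an affine bundle followed by a finite \'etale cover, and $\Sigma$ is the complement of a hyperplane arrangement in a vector space.

Subdivide $\Sigma$ according to which roots have constant term zero. The pieces are again complements of arrangements, hence Tate. Over each piece, the branches through the origin form a germ. Our variety pulls back to a fiber product of its punctual Hilbert schemes, which is Tate by Corollary \ref{cor:punctual}.
\end{proof}

\section{Purity in the Chow Group}\label{sec:chow}
\subsection{A Universal Family}\label{sec:univ}
Fix $n$, and integers $2k\geq r\geq2$. Let $P_0$ be the variety of pairs of idempotent $r\times r$ matrices, of ranks $2$ and $1$. Let $\mathcal V$ and $\mathcal V'$ be the image and kernel of the first idempotent, and $\cN$ the image of the second. The variety $P=P_0\times\A^{2k}$ is affine and Tate. It carries the $2$-form $\varpi=\sum_{i=1}^kdu_i\wedge dv_i$ from $\A^{2k}$, and the bundle
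\[
E=T_{P_0}\oplus\mathcal V'\oplus\cO^{2k-r},\qquad E\oplus\mathcal V\cong T_P.
\]
Let $V_1\subset H^0(P,E)$ and $V_2\subset H^0(P,\cN)$ be finite-dimensional subspaces which surject onto the $2n$-jets at any $2n$ distinct points.

Let $\mathcal S\subset V_1\times P$ consist of the pairs $(h,z)$ such that $h(z)=0$, the derivative $dh_z$ is surjective, and $\varpi$ is nonzero on its kernel. Then $\mathcal S\to V_1$ is a family of surfaces as in Corollary \ref{cor:hom}. Put
\begin{align*}
\mathcal W&=\{(Z_1,Z_2,Z_3,f)\in W_n(\mathcal S)\times V_2:\ f|_{Z_i}=0\text{ for all }i\},\\
\mathcal G&=\{(\zeta,f)\in G_n(\mathcal S)\times V_2:\ f|_{Z_3}=0\}.
\end{align*}
The variety $\mathcal G$ is a vector bundle over $G_n(\mathcal S)$, and is finite over $\mathcal W$.

\begin{prop}\label{prop:univ}
In $A_\bullet(\mathcal W)$ we have
\[
\htau(\mathcal G)=\hA(T_1+T_2+T_3-2\cN^{[2n]})^{1/2}\cap[\mathcal G].
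\]
\end{prop}
\begin{proof}
The identity holds in homology, by Corollary \ref{cor:hom} and \eqref{eq:verdier}. By Lemma \ref{lem:inj}, it remains to show that $\mathcal W$ is Tate.

Stratify $\mathcal W$ by the number $l$ of points in the support and by the lengths of the $Z_i$ at these points. Up to a homeomorphism, ordering the points is a finite \'etale cover. The ordered stratum maps to the variety $Q$ of tuples $(h,z_1,\dots,z_l)$ with distinct $z_j\in\mathcal S_h$.

We check that $Q$ is Tate by building it in stages. The configuration space of $P$ is Tate. Next choose the tangent planes $\ker dh_{z_j}$. The planes in $T_P$ on which $\varpi$ is nonzero form a vector bundle over the product of $P$ with $\operatorname{Gr}(2,2k)\setminus\operatorname{IGr}(2,2k)$, and both Grassmannians are cellular. The choice of the $dh_{z_j}$ with given kernels is a torsor under a product of general linear groups. The choice of $h$ with given $1$-jets is an affine bundle.

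Finally, choose jets of coordinates on $\mathcal S_h$ and of trivializations of $\cN$ at the $z_j$. This is a torsor $Q'\to Q$ under an iterated extension of groups $\mathbb G_a$, $\mathrm{GL}_1$ and $\mathrm{GL}_2$. Over $Q'$, the stratum becomes an affine bundle over the product of $Q'$ with $l$ varieties as in Theorem \ref{thm:tate}. Hence it is Tate.
\end{proof}

We record one more property of $\mathcal G$. Consider the tuples $(h,f,Z_1,Z_2)$ such that $f$ defines a curve on $\mathcal S_h$ near $Z_1\cup Z_2$, both subschemes lie on it, and one of them is a Cartier divisor. They form a nonsingular variety, since finite Cartier divisors deform without obstruction. Disjoint pairs are dense in it, and the product of ideals extends the union map. Consequently:
\begin{equation}\label{eq:cartier}
\text{over this variety, forgetting $Z_3$ is an isomorphism on $\mathcal G$.}
\end{equation}

\subsection{Symplectic Thickenings}
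From now on $\pi$ is Lagrangian. Write $\omega=\omega_{\cC/B}$. The symplectic form enters through the following lemma.

\begin{lem}\label{lem:ev}
There is an isomorphism $T_B\cong p_*\omega$ such that, at every singular point $z$ of a fiber $C_b$, the image of $dp_z$ is the kernel of $\operatorname{ev}_z:H^0(C_b,\omega)\to\omega|_z$.
\end{lem}
\begin{proof}
The action of $J$ and the symplectic form give maps $\pi^*\operatorname{Lie}J\to T_{\bJ}$ and $\pi^*\Omega_B\to T_{\bJ}$. On $J$, both are isomorphisms onto the relative tangent bundle. The resulting isomorphism between their sources extends over $\bJ$, and descends to $\Omega_B\cong\operatorname{Lie}J=(p_*\omega)^\vee$.

For the second assertion we may assume that $p$ has a section $\infty$ in its smooth locus. Let $F=I_z(\infty)$. Since $z$ is singular, $\mathcal End(F)=I_z^\vee$. By Serre duality, the kernel of $H^1(\cO)\to H^1(\mathcal End(F))$ is the line spanned by $\operatorname{ev}_z$. So this element of $\operatorname{Lie}J_b$ acts by zero at $F$. Viewed as a covector on $B$, it therefore annihilates the image of $d\pi_F$.

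The map $p$ factors through $\pi$ by the Abel--Jacobi map, so $\operatorname{ev}_z$ annihilates the image of $dp_z$. This image is a hyperplane, because $\cC$ is nonsingular and $C_b$ has embedding dimension $2$ at $z$.
\end{proof}

\begin{prop}\label{prop:thick}
Let $B'\to B$ be smooth, with $B'$ affine. Let $Z\subset\cC_{B'}$ be a closed subscheme which is finite over $B'$. There are an \'etale neighborhood $\cC^\circ\to\cC_{B'}$ of $Z$, a family as in Section \ref{sec:univ}, and a morphism $(h,f):B'\to V_1\times V_2$, such that $\cC^\circ$ is an open subscheme of the divisor $\{f=0\}$ in $\mathcal S\times_{V_1}B'$, and $\cN|_{\cC^\circ}\cong\omega$.
\end{prop}
\begin{proof}
We construct $\cC^\circ$, thicken it to a family of symplectic surfaces, and embed that family in $P$.

\step1 Take a Jouanolou device of $\cC_{B'}$. Over the affine scheme $Z$, it is isomorphic to the total space of a vector bundle. Extend the tautological section of this bundle to the whole device. Its zero scheme is \'etale over $\cC_{B'}$ along a copy of $Z$. So $Z$ has an affine \'etale neighborhood $\cC^\circ$.

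\step2 Since $\omega$ is generated by its sections on each fiber, the composite $p^*T_{B'}\to p^*T_B\to\omega$ is surjective. Choose a splitting $\kappa$ over $\cC^\circ$. Choose also a section $\ell$ of $p_1^*T_{B'}$ on the affine variety $B'\times B'$, which vanishes on the diagonal and has the identity as its normal derivative. Put
\[
S=\{(z,a,b):\ z\in\cC^\circ,\ a\in\omega|_z,\ b\in B',\ \ell(p(z),b)=\kappa(a)\}.
\]
It contains $\cC^\circ$ as the locus $a=0$, $b=p(z)$. Along this locus, $S$ is \'etale over the total space of $\omega$, and the projection $S\to B'$ has derivative $dp+\kappa$. This derivative is surjective by Lemma \ref{lem:ev}. After shrinking, $S$ is a smooth affine family of surfaces over $B'$, and $\cC^\circ$ is the divisor of the section $a$ of the pull-back of $\omega$.

\step3 By adjunction, $\omega_{S/B'}$ is trivial on $\cC^\circ$. The exterior derivative
\[
H^0(S,\Omega^1_{S/B'})\longrightarrow H^0(Z,\omega_{S/B'}|_Z)
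\]
is $\cO(B')$-linear, and its target is a finite module. It is surjective on each fiber by the formal Poincar\'e lemma, hence surjective. So there are functions $u_i,v_i$ on $S$ such that the relative form $\sum du_i\wedge dv_i$ has no zero on $Z$. Shrinking $S$ and $\cC^\circ$ around $Z$, we may assume that it has no zero at all.

\step4 Choose a map $S\to P_0$ under which $\mathcal V$ and $\cN$ pull back to $T_{S/B'}$ and to $\omega$. Add further pairs of functions $(u_i,0)$, so that $S\to P\times B'$ is a closed embedding. Its normal bundle is stably isomorphic to $E|_S$, and becomes isomorphic to it after adding pairs $(0,0)$. As $P\times B'$ is affine, this isomorphism lifts to a section $h$ of $E$ whose zero scheme agrees with $S$ near $S$. Extend $a$ to a section $f$ of $\cN$, and take $V_1,V_2$ large enough.
\end{proof}

\subsection{Convolution Purity}
Let $\lambda=c_1(T_B)=c_1(\omega_\pi)$.

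\begin{thm}\label{thm:pure}
If $\pi$ is Lagrangian, then $e^{\lambda/2}\cap v(\cK)=[\Gamma]$ in $A_\bullet(\bJ^3)$.
\end{thm}
\begin{proof}
Choose $n$ as in \eqref{eq:q}, and put $(n_1,n_2,n_3)=(n,n,2n)$. Write $W=W_n(\cC)$ and $G_n=G_n(\cC)$. We first prove that
\begin{equation}\label{eq:curve}
\htau(G_n)=\hA(\xi)^{1/2}\cap[G_n]\quad\text{in }A_\bullet(W),
\end{equation}
where
\[
\xi=\sum_{i=1}^3\big(T_{\cC^{[n_i]}}-T_B+\omega^{[n_i]}\big)-2\omega^{[2n]}+2T_B.
\]

\step1 Let $\widetilde B$ be a Jouanolou device of $B$, and $\widetilde Y$ a Jouanolou device of $\cC^{[n]}\times_B\cC^{[n]}\times_B\widetilde B$. Embed $\widetilde Y$ over $\widetilde B$ as a closed subscheme of $B'=\widetilde B\times\A^l$. Let $Z\subset\cC_{B'}$ be the union of the two universal subschemes over $\widetilde Y$, and apply Proposition \ref{prop:thick}.

Let $W^\circ\subset\mathcal W\times_{V_1\times V_2}B'$ be the open subset where $Z_3$ lies in $\cC^\circ$ and embeds in $\cC_{B'}$. With its reduced structure, it is \'etale over $W\times_BB'$, and so smooth over $W$.

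The pull-back $A_\bullet(W)\to A_\bullet(W^\circ)$ is injective. Indeed, let $\widetilde W\to W$ be the tower of affine bundles obtained from $\widetilde Y$ by base change. Subschemes supported on $Z$ lift uniquely to $\cC^\circ$, so $\widetilde W\to W$ factors through $W^\circ$. A morphism between smooth $W$-schemes is a local complete intersection. Hence the isomorphism $A_\bullet(W)\cong A_\bullet(\widetilde W)$ factors through $A_\bullet(W^\circ)$.

\step2 Let $G^\circ$ be the open subscheme of $\mathcal G\times_{V_1\times V_2}B'$ lying over $W^\circ$. It is cut out in the Cohen--Macaulay variety $\mathcal G\times B'$ by $\dim(V_1\times V_2)$ equations, and its expected dimension is $\dim B'+2n$. Where $Z_1$ or $Z_2$ is Cartier, \eqref{eq:cartier} shows that $G^\circ$ is the graph of the product of ideals. There it is nonsingular of the expected dimension. The rest has dimension at most $\dim B'+2n-2$, by Lemma \ref{lem:W}.

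So the equations form a regular sequence, and $G^\circ$ is normal. It is finite and birational over the closure of the graph of union. Therefore $G^\circ=G_n\times_WW^\circ$.

\step3 Apply the refined Gysin map of $B'\to V_1\times V_2$ to Proposition \ref{prop:univ}. By Step 2 and \eqref{eq:verdier},
\[
\htau(G^\circ)=\hA(T_1+T_2+T_3-2\omega^{[2n]}+2T_{B'})^{1/2}\cap[G^\circ]\quad\text{in }A_\bullet(W^\circ).
\]
The Hilbert scheme of the curve is the zero scheme of a regular section of $\cN^{[n_i]}$ on the Hilbert scheme of the surface. Thus $T_i=T_{\cC^{[n_i]}}-T_B+\omega^{[n_i]}$ in $K$-theory. So the displayed identity is the pull-back of \eqref{eq:curve}, multiplied by $\hA(T_{B'/B})$. By Step 1, this proves \eqref{eq:curve}.

\step4 Put $a_i=\omega^{[n_i]}-p_*\omega$. By Serre duality, $a_i^\vee$ is the relative tangent bundle of $\cC^{[n_i]}\to\bJ$. Since $T_B\cong p_*\omega$, we get
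\[
\hA(\xi)^{1/2}=\hA(a_1+a_2)\,p_1^*\ft\,p_2^*\ft\,p_3^*\ft.
\]
On the other hand, $\htau(G_n)=\hA(a_1+a_2)\cap q^*\htau(G)$ by Lemma \ref{lem:W}. Push \eqref{eq:curve} forward along the first map in \eqref{eq:q}. Since $q$ is smooth, projective and surjective, $q^*$ is injective. We obtain
\[
\htau(G)=p_1^*\ft\,p_2^*\ft\,p_3^*\ft\cap[\Gamma]\quad\text{in }A_\bullet(\bJ^3).
\]
This is the assertion, because $\cK=\nu_*\cO_G$ and $c_1(\omega_G)=\lambda$ by Proposition \ref{prop:G}.
\end{proof}

\section{The Beauville Decomposition}\label{sec:dec}
\subsection{Fourier Vanishing}
Let $\mathcal A=\bigoplus_k\operatorname{Corr}^k_B(\bJ,\bJ)$, and put
\[
\fS=e^{\lambda/2}\cap v(\cP)\in\mathcal A.
\]
It differs from $\mathfrak F$ by an invertible class from $B$, which is central in $\mathcal A$. The formula for the inverse kernel gives $\fS^2=(-1)^g\iota$. The Mukai vector of the structure sheaf of the small diagonal is $\ft^{-1}[\Delta^{sm}]$. So Theorem \ref{thm:pure} says that
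\begin{equation}\label{eq:conv}
\fS\circ[\Gamma]\circ(\fS^{-1}\times\fS^{-1})=\ft^{-1}[\Delta^{sm}].
\end{equation}

Adjoin to $\mathcal A$ an element $\psi$ such that $[\psi,c]=kc$ for $c$ of degree $k$. Put
\[
\Psi=\fS\psi\fS^{-1}=\fS^{-1}\psi\fS,\qquad H=\psi-\Psi=[\psi,\fS]\,\fS^{-1}\in\mathcal A.
\]

\begin{prop}\label{prop:H}
The correspondence $H$ has degree zero.
\end{prop}
\begin{proof}
Let $\mathcal M\subset\mathcal A$ be the commutative algebra of multiplications by classes in $A^\bullet(\bJ)$. Let $\mathcal M'=\fS^{-1}\mathcal M\fS$. By \eqref{eq:conv}, $\mathcal M'$ consists of the correspondences $p_{23*}(p_1^*\alpha\cap[\Gamma])$. Since $[\Gamma]$ is homogeneous, $\mathcal M'$ is stable under $\ad\psi$, as is $\mathcal M$. Conjugation by $\fS$ exchanges the two algebras, so both are also stable under $\ad\Psi$.

Let $\e\in\mathcal M$ be multiplication by $-\theta$. By Proposition \ref{prop:theta} and Theorem \ref{thm:pure}, one of $\fS$ and $\fS\iota=\pm\fS^{-1}$ equals
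\[
\exp(\e)\circ p_{23*}\big(p_1^*(e^\theta\ft)\cap[\Gamma]\big)\circ\exp(\e).
\]
The middle factor is invertible. So it is a nonzero rational multiple of $\exp(\f)$, for a nilpotent $\f\in\mathcal M'$. For both signs, conjugation by $\exp(\pm\e)\exp(\pm\f)\exp(\pm\e)$ takes $\psi$ to $\Psi$. Moving one factor to the other side, we find
\[
\Psi\pm[\Psi,\e]=\psi\mp[\psi,\f]\mp\exp(\pm\ad\f)\,\e.
\]
The sum and the difference of these two identities give
\[
H=\sinh(\ad\f)\,\e,\qquad[\Psi,\e]+[\psi,\f]+\cosh(\ad\f)\,\e=0.
\]

Now $[\f,H]$ lies in $\mathcal M'$, so $(\ad\f)^2H=0$. The first identity then gives $(\ad\f)^3\e=0$ and $H=[\f,\e]$. Put $D=\psi+\Psi$. The second identity becomes
\[
[D,\e]+\tfrac12[D,\f]=0.
\]
Thus $[D,\e]$ and $[D,\f]$ lie in $\mathcal M\cap\mathcal M'$, and commute with both $\e$ and $\f$. It follows that $[D,H]=0$. As $D=2\psi-H$, we conclude that $[\psi,H]=0$.
\end{proof}

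Let $\fS_i$ and $\fS_i^{-1}$ be the components of $\fS$ and $\fS^{-1}$ of codimension $i$ in $\bJ^2$, that is, of degree $i-g$. Put $w=H+g$. By definition $w\fS=\sum_ii\,\fS_i$, and since $w$ has degree zero we get $w\fS_i=i\,\fS_i$. Hence the correspondences
\[
\fp_i=\fS_i\circ\fS^{-1}\qquad(i\geq0)
\]
have sum $1$ and satisfy $w\fp_i=i\fp_i$. So they are the spectral projectors of $w$. In particular they are orthogonal, and they are polynomials in $w$. They therefore have degree zero, which is the full Fourier vanishing:
\begin{equation}\label{eq:FV}
\fS_i\circ\fS_j^{-1}=0\quad\text{if }i+j\neq2g,\qquad\fp_i=\fS_i\circ\fS^{-1}_{2g-i}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
Conjugation by $\fS$ exchanges $\psi$ and $\Psi$, and so takes $w$ to $2g-w$. Thus $\fS\fp_i=\fp_{2g-i}\fS$. This proves that $\fp_i=0$ for $i>2g$, and it proves (1).

Over a small open subset of $B$, the map $\pi$ is smooth and $\fS=\operatorname{ch}(\cP)$. There the $\fp_i$ are the projectors of \cite{DM}, with realizations $R^i\pi_*\Q[-i]$. By full support, the realization of $\fp_i$ over $B$ is concentrated in perverse degree $g+i$. So the decomposition splits the perverse filtration.

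An element $c\in\mathcal A$ acts on binary correspondences by
\[
c\cdot\mu=c\circ\mu-\mu\circ(c\times1)-\mu\circ(1\times c),
\]
and $\psi$ acts by the degree. Since $[\Gamma]$ has degree $-g$, it is annihilated by $\psi-g$. By \eqref{eq:conv}, the class $\ft^{-1}[\Delta^{sm}]$ is then annihilated by $\Psi-g=\psi-w$. The part of degree zero of this identity is $w\cdot[\Delta^{sm}]=0$. This is (2).

In particular $w$ is a derivation of $A^\bullet(\bJ)$. The parts of positive degree now say that $w$ acts by $k$ on the component of $\ft^{-1}$ of codimension $k$. The same then holds for $\log\ft$, whose component of codimension $2i$ is a nonzero multiple of $\operatorname{ch}_{2i}(T_{\bJ})$. The odd Chern characters vanish, as $T_{\bJ}$ is self-dual. Newton's identities give (3). \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
The bigrading is (2). On the generic fiber $w(\theta)=2\theta$, so $w(\theta)=2\theta+\pi^*\beta$ for some $\beta\in A^1(B)$. Classes from $B$ have weight zero, so $\Theta=\theta+\frac12\pi^*\beta$ has weight $2$. By (3), the class $\Theta^{g-i+1}c$ has weight $2g+2$, and hence vanishes.
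\end{proof}

\subsection{Examples}
The first example lists the main fibrations to which the theorem applies. The second explains the convention on symplectic forms.

\begin{example}
Let $(S,L)$ be a polarized $K3$ surface of genus $g$ such that all curves in $|L|$ are integral; this holds if $L$ generates $\operatorname{Pic}(S)$. Then $\bJ\to|L|$ is the Beauville--Mukai system, and $\bJ$ is a hyper-K\"ahler variety of $K3^{[g]}$-type. The universal curve has no section in general, and its singularities become arbitrarily complicated as $g$ grows. Theorem \ref{thm:main} applies in every genus. It also applies to the degree zero compactified Jacobian of the family of integral spectral curves of the $\mathrm{GL}_r$ Hitchin system.
\end{example}

\begin{example}\label{ex:alg}
Over a non-proper base, a transcendental symplectic form is not enough. Let $B=D_1\times D_2$, where $D_i$ is the complement of a very general point in a nonsingular projective curve of genus at least $2$. Let $\cC\to B$ be a constant family of nonsingular curves of genus $2$. Each $D_i$ has a holomorphic $1$-form without zeros, so $\pi$ is Lagrangian for a holomorphic symplectic form. However, $c_2(T_{\bJ})=\pi^*(K_{D_1}\times K_{D_2})$ is nonzero, by Mumford's theorem on zero-cycles. It has weight zero for every multiplicative decomposition, so (3) fails.
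\end{example}

\end{document}
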